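\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Pds}{\mathcal P_{d,s}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}

\title{Exact Global Rates of Convergence for Log-concave\\ and $s$-concave Density Estimation in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, the minimax squared Hellinger risk for estimating an $s$-concave density on $\RR^d$, for every $d\ge1$ and every real $s$. When $s>-1/d$, a range that includes the log-concave case, the risk has order $n^{-4/5}$ for $d=1$, order $n^{-2/3}(\log n)^{1/3}$ for $d=2$, and order $n^{-2/(d+1)}$ for $d\ge3$. The maximum likelihood estimator (MLE) attains this order in every case, uniformly over the whole class. When $s\le-1/d$, no MLE exists and the minimax risk does not tend to zero.
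\end{abstract}

\section{Introduction and overview}

\subsection{Definitions and notation}

This paper concerns the worst-case Hellinger risk of density estimators under concavity constraints. For $s\in\RR$, let $\Pds$ be the class of upper semicontinuous probability densities $p:\RR^d\to[0,\infty)$ such that $\{p>0\}$ is convex and, on this set,
\[
p^s\text{ is convex if }s<0,\qquad \log p\text{ is concave if }s=0,\qquad p^s\text{ is concave if }s>0 .
\]
These are the \emph{$s$-concave} densities, and $\mathcal P_{d,0}$ is the \emph{log-concave} class. Each class is invariant under invertible affine changes of variables, and
\begin{equation}\label{eq:nest}
\mathcal P_{d,s'}\subset\Pds\qquad\text{for }s<s'.
\end{equation}
The loss is $H^2(p,q)=\frac12\int(\sqrt p-\sqrt q)^2$. For $n\ge2$ put
\begin{equation}\label{eq:rate}
r_n=\begin{cases}
n^{-4/5},& d=1,\\
n^{-2/3}(\log n)^{1/3},& d=2,\\
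n^{-2/(d+1)},& d\ge3.
\end{cases}
\end{equation}

We write $|A|$ for Lebesgue measure, $B$ for the closed Euclidean unit ball, and $M_p=\sup p$. For an ellipsoid $E$, the set $E^{(r)}$ is its dilation by the factor $r$ about its center. The distance from a function $f$ to the affine functions on $E$ is
\[
\omega(f,E)=\min_{\ell\text{ affine}}\ \sup_E|f-\ell| .
\]
Unless stated otherwise, $c$, $C$ and the constants in $\asymp$ are positive and depend only on $d$ and $s$. Expectations of suprema may be read as outer expectations.

\subsection{Motivation}

The MLE over $\Pds$ needs no tuning parameter and is affine equivariant, and for $s<0$ the model allows polynomial tails. The basic question is whether another estimator can have a smaller order of risk. The usual entropy method cannot answer this for $d\ge3$, because the bracketing entropy integral diverges. In such situations maximum likelihood can be suboptimal \cite{BM}. For $d=2$ the integral converges, but the known entropy bounds differ by a logarithmic factor \cite{KS}, and the minimax rate itself has not been identified.

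\subsection{Review of earlier work}

\subsubsection{The case $d=1$}
Doss and Wellner \cite{DW} proved that the MLE satisfies $H^2(\widehat p_n,p_0)=O_p(n^{-4/5})$ for each fixed $p_0\in\mathcal P_{1,s}$ with $s>-1$, and that no MLE exists for $s<-1$. They left open both a uniform risk bound for $s<0$ and existence at $s=-1$. For $s=0$, Kim and Samworth \cite{KS} proved the uniform risk bound and a matching minimax lower bound.

\subsubsection{Log-concave densities with $d\ge2$}
Kim and Samworth \cite{KS} obtained the minimax lower bound $cn^{-2/(d+1)}$ for all $d\ge2$. They bounded the risk of the MLE by $Cn^{-2/(d+1)}\log n$ for $d=2,3$. After a first polynomial bound by Carpenter et al.\ \cite{CDSS}, Kur, Dagan and Rakhlin \cite{KDR} proved the bound $Cn^{-2/(d+1)}\log n$ for $d\ge4$, and stated their belief that its logarithm is redundant. The survey \cite{Sam} records the logarithmic gap for every $d\ge2$. Faster rates at densities with special structure appear in \cite{FGKS,KG}.

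\subsubsection{$s$-concave densities with $d\ge2$}
Seregin and Wellner \cite{SW} established existence and consistency of the MLE for $s>-1/d$. In the same range, Han \cite{Han} proved that $H^2(\widehat p_n,p_0)$ is $O_p(n^{-2/(d+1)})$ up to powers of $\log n$.

\subsection{What is proved here}

We show that the minimax risk and the maximal risk of the MLE both have order $r_n$ for all $d\ge1$ and $s>-1/d$. In the log-concave case the comparison with earlier work is as follows.
\begin{center}
\begin{tabular}{llll}
\toprule
 & earlier lower bound & earlier bound for the MLE & exact order\\
\midrule
$d=2$ & $n^{-2/3}$ & $n^{-2/3}\log n$ & $n^{-2/3}(\log n)^{1/3}$\\
$d=3$ & $n^{-1/2}$ & $n^{-1/2}\log n$ & $n^{-1/2}$\\
$d\ge4$ & $n^{-2/(d+1)}$ & $n^{-2/(d+1)}\log n$ & $n^{-2/(d+1)}$\\
\bottomrule
\end{tabular}
\end{center}
Thus the belief expressed in \cite{KDR} is correct, and it extends to $d=3$. In the plane, neither earlier bound is sharp. We also settle the two questions from \cite{DW} mentioned above.

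The proof uses no entropy bound for the whole model. We cover most of the support of $p_0$ by ellipsoids on which $p_0$ varies by a bounded factor. On each ellipsoid, we compare the fluctuation of the log-likelihood of a competitor $p$ with the Hellinger loss of $p$ on a larger concentric ellipsoid. If that loss is large, it dominates the fluctuation. If it is small, convexity forces $p^s$ to be Lipschitz on the smaller ellipsoid, so $p$ lies locally in a much smaller class. Adding up the local bounds is then a problem in convex geometry.

Section~\ref{sec:mle} gives basic properties of the likelihood. Section~\ref{sec:main} states the rate theorems, and Section~\ref{sec:general} states the covering theorem and the local inequality behind them. Section~\ref{sec:summary} lists remaining problems. Sections~\ref{sec:proofs} and~\ref{sec:app} contain the proofs.

\section{Maximum likelihood estimators: basic properties}\label{sec:mle}

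\begin{assumption}\label{ass}
The observations $X_1,\dots,X_n$ are independent, with law $P_0$ and density $p_0\in\Pds$.
\end{assumption}

Let $\PP_n$ be the empirical measure and put $\nu_n=\PP_n-P_0$. An MLE $\widehat p_n$ is any measurable maximizer of $\PP_n\log p$ over $\Pds$. For $s>-1/d$ a maximizer exists almost surely when $n>\max\{d,d/(1+sd)\}$ \cite{SW}. We do not need it to be unique. Set
\[
n_0=\max\{d+1,\ d/(1+sd)\}.
\]
Nonexistence for $s<-1/d$ is known \cite{DW,Han}. A similar example covers the endpoint.

\begin{proposition}\label{prop:nonexist}
If $s\le-1/d$, then the likelihood is unbounded on $\Pds$ for every sample.
\end{proposition}

\begin{proof}
Take $R>\max_i\|X_i-X_1\|$ and let $p_\epsilon(x)=c_\epsilon(\epsilon+\|x-X_1\|)^{-d}\one\{\|x-X_1\|\le R\}$. The normalizing constant $c_\epsilon$ has order $1/\log(1/\epsilon)$ as $\epsilon\downarrow0$. We have $p_\epsilon\in\mathcal P_{d,-1/d}\subset\Pds$, and
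\[
\sum_i\log p_\epsilon(X_i)\ge d\log(1/\epsilon)-n\log\log(1/\epsilon)-O(1)\to\infty.\qedhere
\]
\end{proof}

By \eqref{eq:nest}, upper bounds need only be proved for $-1/d<s<0$. In that range we write
\[
\beta=-1/s>d,\qquad \theta=d/\beta<1,\qquad p=f^{-\beta},\qquad p_0=f_0^{-\beta},
\]
where $f,f_0:\RR^d\to(0,\infty]$ are closed convex functions.

\begin{lemma}\label{lem:level}
Let $-1/d<s<0$ and $p\in\Pds$. Then $p$ attains its supremum, the set $\{p\ge u\}$ is a convex body for $0<u<M_p$, and
\[
|\{p\ge u\}|\le2^\beta M_p^{\theta-1}u^{-\theta}\qquad\text{for all }u>0.
\]
\end{lemma}

\begin{proof}
For $a>\inf f$, the closed convex set $\{f\le a\}$ has interior points and finite volume, so it is compact. Hence $f$ attains its minimum $\mu=M_p^{-1/\beta}$, say at $0$. For $u\le M_p$ put $\lambda=(M_p/u)^{1/\beta}\ge1$. If $f(x)\le\lambda\mu$, then $f(x/\lambda)\le2\mu$ by convexity. Therefore $|\{p\ge u\}|\le\lambda^d|\{f\le2\mu\}|\le\lambda^d2^\beta/M_p$.
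\end{proof}

Likelihood ratios and $H$ are affine invariant, so we may rescale to make $M_{p_0}=1$. For $k\ge1$ we then put
\[
K_k=\{f_0\le2^k\},\qquad A_k=\{2^{k-1}\le f_0<2^k\},\qquad w_k=2^{-k(\beta-d)}.
\]
The layers $A_k$ partition $\{p_0>0\}$, and Lemma~\ref{lem:level} gives
\begin{equation}\label{eq:layers}
|K_k|\le C2^{kd},\qquad P_0(A_k)\le Cw_k,\qquad P_0(K_k^c)\le Cw_k.
\end{equation}
The next result is a uniform version of the boundedness of the MLE proved in \cite{SW}.

\begin{proposition}\label{prop:bounded}
Let Assumption~\ref{ass} hold with $-1/d<s<0$ and $M_{p_0}=1$.
\begin{enumerate}[label=(\roman*)]
\item There are a constant $M=M(d,s)\ge1$ and an event $\Omega_n$ with $\Pr(\Omega_n^c)\le Ce^{-cn}$ such that, on $\Omega_n$, every $p\in\Pds$ with $M_p>M$ satisfies $\PP_n\log(p/p_0)\le-1$.
\item If $n\ge n_0$, then $\EE\{\sup_{p\in\Pds}\PP_n\log(p/p_0)\}^2\le Cn^{d+1}$.
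\end{enumerate}
\end{proposition}

\section{Main results: log-concave and $s$-concave classes}\label{sec:main}

The first theorem controls the likelihood ratio and the Hellinger distance together.

\begin{theorem}\label{thm:upper}
Let Assumption~\ref{ass} hold with $d\ge1$, $s>-1/d$ and $n\ge n_0$. Then
\begin{equation}\label{eq:upper}
\EE\sup_{p\in\Pds}\Big\{\PP_n\log\frac p{p_0}+\frac18H^2(p,p_0)\Big\}\le Cr_n .
\end{equation}
The constant depends only on $d$ and $s$, and only on $d$ when $s\ge0$.
\end{theorem}

The second theorem shows that neither the rate nor the range of $s$ can be improved. Here an estimator $\widetilde p_n$ is any measurable density-valued function of the sample.

\begin{theorem}\label{thm:lower}
Let $d\ge1$ and $s\in\RR$.
\begin{enumerate}[label=(\roman*)]
\item For all $n\ge2$, $\inf_{\widetilde p_n}\sup_{p_0\in\Pds}\EE H^2(\widetilde p_n,p_0)\ge cr_n$.
\item For every sequence of estimators $\widetilde p_n$ and every positive sequence $\epsilon_n=o(r_n)$, there is a fixed $p_0\in\Pds$ under which $H^2(\widetilde p_n,p_0)$ is not $O_p(\epsilon_n)$.
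\item If $s\le-1/d$, then $\inf_{\widetilde p_n}\sup_{p_0\in\Pds}\EE H^2(\widetilde p_n,p_0)\ge c$ for all $n$.
\end{enumerate}
\end{theorem}

For $d\ne2$, part (i) is essentially Theorem~1 of \cite{KS}. The new case is $d=2$.

\begin{corollary}\label{cor:minimax}
Let $d\ge1$, $s>-1/d$ and $n\ge n_0$. Every MLE $\widehat p_n$ over $\Pds$ satisfies
\[
\sup_{p_0\in\Pds}\EE H^2(\widehat p_n,p_0)\ \asymp\ \inf_{\widetilde p_n}\sup_{p_0\in\Pds}\EE H^2(\widetilde p_n,p_0)\ \asymp\ r_n,
\]
and $\sup_{p_0\in\Pds}\EE\,\PP_n\log(\widehat p_n/p_0)\le Cr_n$.
\end{corollary}

\begin{proof}
Both terms in \eqref{eq:upper} are nonnegative at $p=\widehat p_n$. The lower bound is Theorem~\ref{thm:lower}(i).
\end{proof}

\begin{corollary}
For $n\ge d+1$, the log-concave MLE satisfies
\[
\sup_{p_0\in\mathcal P_{d,0}}\EE\int\widehat p_n\log(\widehat p_n/p_0)\asymp r_n .
\]
\end{corollary}

\begin{proof}
The integral is at least $2H^2(\widehat p_n,p_0)$. It is at most $\PP_n\log(\widehat p_n/p_0)$ by the first-order condition for the log-concave MLE \cite[Remark~2.3]{DSS}.
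\end{proof}

\section{Main results: a covering theorem and a local inequality}\label{sec:general}

By John's theorem, every convex body has an affine image $K$ with $B\subset K\subset dB$. For such $K$, let $\gamma(x)=\inf\{r>0:x\in rK\}$ be its gauge, and call $t(x)=1-\gamma(x)$ the \emph{depth} of $x$. The function $t$ is concave and $1$-Lipschitz, and
\begin{equation}\label{eq:depth}
x+t(x)B\subset K\quad(x\in K),\qquad |\{x\in K:t(x)\le u\}|\le d\,u\,|K|\quad(u>0).
\end{equation}

\begin{theorem}\label{thm:cover}
Let $K$ be a convex body with $B\subset K\subset dB$, let $0<\tau<1$, and let $A\subset\{t\ge\tau\}$. Then $A$ is covered by finitely many ellipsoids $E_j$, with centers $x_j\in A$, that have the following properties. All constants depend only on $d$.
\begin{enumerate}[label=(\roman*)]
\item Each $E_j^{(16)}$ lies in $K$, and no point lies in more than $C_d$ of the sets $E_j^{(8)}$.
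\item For $0<u\le1$, the index set $\mathcal J_u=\{j:u\le t(x_j)<2u\}$ satisfies
\[
\sum_{j\in\mathcal J_u}|E_j|\le Cu,\qquad\sum_{j\in\mathcal J_u}|E_j|^{-1}\le Cu^{-d},\qquad\#\mathcal J_u\le Cu^{-(d-1)/2}.
\]
\item If $d=2$, then every convex $f:K\to[0,1]$ satisfies
\[
\sum_j\omega(f,E_j^{(4)})^{2/3}|E_j|^{1/3}\le C\{\log(e/\tau)\}^{1/3}.
\]
\end{enumerate}
\end{theorem}

The ellipsoids come from truncated Macbeath regions. Packing arguments with Macbeath regions go back to \cite{ELR,BL}, and counts of order $u^{-(d-1)/2}$ for the untruncated regions are known \cite{AFM}. Part (iii) is the source of the exponent $1/3$. It expresses the fact that a bounded convex function cannot be strongly curved at all depths at once.

Following \cite{BM,vdG}, we replace the log-likelihood ratio by
\[
g_p=\log\frac{p+p_0}{2p_0}\qquad\text{on }\{p_0>0\}.
\]

\begin{theorem}\label{thm:local}
Let Assumption~\ref{ass} hold with $-1/d<s<0$, and let $a,M,\kappa>0$. Let $E$ be an ellipsoid with $a\le f_0\le4a$ on $E^{(4)}$, and let $S\subset E$ be a Borel set. Put
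\[
m=a^{-\beta}|E|,\qquad\omega=a^{-1}\omega(f_0,E^{(4)}),\qquad b=1+\log(1+a^\beta M),
\]
and
\[
\eta=\begin{cases}\{\omega^{d/2}/(nm)\}^{4/(d+4)},&d\le3,\\ (nm)^{-4/(2d+1)},&d\ge4.\end{cases}
\]
Then, with $C$ depending only on $d$, $s$ and $\kappa$,
\begin{equation}\label{eq:local}
\EE\sup_{p\in\Pds,\ M_p\le M}\Big\{\nu_n(g_p\one_S)-\kappa\int_{E^{(4)}}(\sqrt p-\sqrt{p_0})^2\Big\}_+\le C\Big(\frac{b^{d+3}}n+m\eta\Big).
\end{equation}
\end{theorem}

The left side is an offset empirical process, of the kind studied for least squares in \cite{LRS}. What matters here is that the offset is measured on a larger set than the process. Convexity then gives interior regularity, and bounded overlap still allows the inequalities to be added.

\section{Summary and further problems}\label{sec:summary}

The $s$-concave MLE is minimax optimal up to constant factors in every dimension, throughout the range of $s$ in which it exists. Three questions are not answered here.

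\subsection{The constants}
Our upper-bound constants grow with $d$ and diverge as $s\downarrow-1/d$. We have not found their true order in either limit.

\subsection{Entropy and other losses}
Our argument does not determine the Hellinger bracketing entropy of the standardized planar log-concave class. The bounds in \cite{KS} are $c\epsilon^{-1}$ and $C\epsilon^{-1}\log^{3/2}(1/\epsilon)$, and \eqref{eq:rate} suggests the order $\epsilon^{-1}\log^{1/2}(1/\epsilon)$. For total variation loss, Corollary~\ref{cor:minimax} bounds the risk of the MLE by $Cr_n^{1/2}$, but we do not claim that this is sharp.

\subsection{Other transformations}
Doss and Wellner \cite{DW} also treat densities $h\circ\varphi$ on $\RR$, with $\varphi$ concave and $h$ a general increasing function. Theorem~\ref{thm:upper} applies to any model contained in some $\Pds$ with $s>-1/d$. Transformations whose classes have no such inclusion would need a separate argument.

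\section{Main results: proofs}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
We begin with a deterministic estimate. Suppose that $0<v\le1$, $\Delta\ge0$, and
\begin{equation}\label{eq:convmass}
\PP_n(D)\le|D|/v+\Delta\qquad\text{for all closed convex sets }D.
\end{equation}
Let $M_p\ge1$ and put $u_0=(2^\beta M_p^{\theta-1}/v)^{1/\theta}$, so that $M_p/u_0\le M_p^{1/\theta}$. By Lemma~\ref{lem:level},
\[
\PP_n(p\ge u)\le(u_0/u)^\theta+\Delta\one\{u\le M_p\}.
\]
Insert this in $\PP_n\log p\le\log u_0+\int_{u_0}^\infty\PP_n(p\ge u)\,du/u$ to get
\begin{equation}\label{eq:peak}
\theta\,\PP_n\log p\le1+\log(2^\beta/v)-(1-\theta-\Delta)\log M_p .
\end{equation}

(i) Take $\Delta=(1-\theta)/2$, and fix $k=k(d,s)$ with $P_0(K_k^c)\le\Delta/4$. By \eqref{eq:layers} and John's theorem, $K_k$ lies in an ellipsoid of volume at most $C$. Lemma~\ref{lem:entropy}(ii) gives at most $C$ Borel sets $D_i$ such that, for each closed convex $D$, some $D_i$ contains $D\cap K_k$ and has $|D_i|\le|D|+\Delta/4$. Since $p_0\le1$, the set $D_i\cup K_k^c$ contains $D$ and has $P_0$-measure at most $|D|+\Delta/2$. Hoeffding's inequality for these finitely many sets shows that \eqref{eq:convmass} holds with $v=1$, except on an event of probability at most $Ce^{-cn}$.

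Next, \eqref{eq:layers} gives $P_0(p_0^{-\Delta})\le C\sum_kw_k^{1/2}\le C$. By the exponential Markov inequality there is $C_1=C_1(d,s)$ with $\Pr\{\PP_n\log(1/p_0)>C_1\}\le e^{-n}$. Outside these two events, \eqref{eq:peak} gives
\[
\PP_n\log(p/p_0)\le C-(\Delta/\theta)\log M_p\qquad\text{when }M_p\ge1.
\]
This proves (i).

(ii) Let $v_n$ be the minimum of $1$ and the volumes of all simplices spanned by $d+1$ of the observations. A convex set that contains more than $d$ observations has volume at least $v_n$. So \eqref{eq:convmass} holds with $v=v_n$ and $\Delta=d/n\le1-\theta$. Use \eqref{eq:peak} when $M_p\ge1$, and $\PP_n\log p\le0$ otherwise, to obtain
\[
0\le\sup_p\PP_n\log(p/p_0)\le C+C\log(1/v_n)+\PP_n\log(1/p_0).
\]
The last term has bounded second moment by \eqref{eq:layers}. Also $\EE\log^2v_n\le n^{d+1}\EE\log^2v_{d+1}$.

If $v_{d+1}\le\epsilon<1$, then some $X_i$ with $2\le i\le d+1$ lies within distance $(d!\,\epsilon)^{1/d}$ of the affine hull of its predecessors. We use this in coordinates, obtained by a volume-preserving affine map, in which $K_k\subset C2^kB$. Since $p_0\le1$,
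\[
\Pr(v_{d+1}\le\epsilon)\le Cw_k+C2^{k(d-1)}\epsilon^{1/d}\qquad(k\ge1).
\]
With $\epsilon=2^{-kd^2}$ the right side is $C(w_k+2^{-k})$. Hence $\EE\log^2v_{d+1}\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
For $x$ in the interior of $K$, define the symmetric convex body
\[
\cM(x)=\{y:\ x+y\in K,\ x-y\in K,\ \|y\|^2\le t(x)\}.
\]
It contains $t(x)B$.

\textbf{Step 1: Construction and overlap.} The set $\{(x,y):y\in\cM(x)\}$ is convex, because $t$ is concave. If $x'=x+y/2$ with $y\in\cM(x)$, then
\[
x'=\tfrac12x+\tfrac12(x+y),\qquad x=\tfrac23x'+\tfrac13(x-y),\qquad x\pm y\in K.
\]
Consequently, for $x'\in x+\frac12\cM(x)$,
\begin{equation}\label{eq:slow}
\tfrac12t(x)\le t(x')\le\tfrac32t(x),\qquad\tfrac12\cM(x)\subset\cM(x')\subset\tfrac32\cM(x).
\end{equation}

Let $\lambda=1/(64\sqrt d)$. Choose a maximal family of points $x_j\in A$ for which the sets $D_j=x_j+\lambda\cM(x_j)$ are disjoint. The family is finite, since each $D_j$ contains a ball of radius $\lambda\tau$. For any $x\in A$, the set $x+\lambda\cM(x)$ meets some $D_j$ at a point $z$. By \eqref{eq:slow}, $\cM(x)\subset2\cM(z)\subset3\cM(x_j)$, so $x\in x_j+4\lambda\cM(x_j)$. John's theorem for symmetric bodies gives an ellipsoid $E_j$ centered at $x_j$ with
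\[
x_j+4\lambda\cM(x_j)\subset E_j\subset x_j+\tfrac1{16}\cM(x_j).
\]
These ellipsoids cover $A$, and $E_j^{(16)}\subset K$.

If $z\in E_j^{(8)}$, then \eqref{eq:slow} gives $\frac23\cM(z)\subset\cM(x_j)\subset2\cM(z)$. Thus $D_j\subset z+2\cM(z)$ and $|D_j|\ge(2\lambda/3)^d|\cM(z)|$. There are at most $(3/\lambda)^d$ such indices $j$, which proves (i).

\textbf{Step 2: Counting.} We claim that
\begin{equation}\label{eq:barrier}
\int_{\{t\ge u\}}|\cM(x)|^{-2}\,dx\le Cu^{-d}\qquad(0<u\le1).
\end{equation}
We use the universal barrier of Nesterov and Nemirovskii \cite{NN}. Put
\[
h_x(v)=\sup_{z\in K}(z-x)\cdot v,\qquad V(x)=\int_{\RR^d}e^{-h_x(v)}\,dv .
\]
For $x\notin K$ we have $V(x)=\infty$, since $h_x<0$ on an open cone. For $x$ in the interior of $K$ we have $h_x(v)\ge t(x)\|v\|$, so $V$ is finite and smooth there. If $U$ has the log-concave density $e^{-h_x}/V(x)$, then
\[
\nabla\log V(x)=\EE U,\qquad\nabla^2\log V(x)=\operatorname{Cov}(U),\qquad V(x+y)=V(x)\,\EE e^{y\cdot U}.
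\]
Differentiating $\int e^{-rh_x}=r^{-d}V(x)$ at $r=1$ gives $\EE h_x(U)=d$. Hence $\|\EE U\|\le d/t(x)$.

There is an absolute constant $c_0\in(0,1]$ such that every real log-concave variable $Y$ with variance at most $c_0$ has $\EE e^{|Y|}<\infty$; see \cite[Lemma~5.7]{LV}. Linear images of $U$ are log-concave. So $y^\top\operatorname{Cov}(U)y\le c_0$ implies $V(x\pm y)<\infty$, and therefore $x\pm y\in K$.

Now let $\Psi(x)=\log V(x)+\|x\|^2/(2u)$. For $t(x)\ge u$ we have shown that
\[
\{y:y^\top\nabla^2\Psi(x)y\le c_0\}\subset\cM(x),\qquad\|\nabla\Psi(x)\|\le2d/u .
\]
The inclusion gives $|\cM(x)|^{-2}\le C\det\nabla^2\Psi(x)$. The map $\nabla\Psi$ is injective by strict convexity, so the change of variables $x\mapsto\nabla\Psi(x)$ proves \eqref{eq:barrier}.

For $j\in\mathcal J_u$, the disjoint sets $D_j$ lie in $\{u/2\le t\le3u\}$, and $|D_j|\asymp|E_j|\asymp|\cM(x)|$ for $x\in D_j$. The first two bounds in (ii) now follow from \eqref{eq:depth} and \eqref{eq:barrier}. The third follows from them by the Cauchy--Schwarz inequality.

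\textbf{Step 3: The planar estimate.} Let $d=2$, $t_j=t(x_j)$ and $\omega_j=\omega(f,E_j^{(4)})$. We show that
\begin{equation}\label{eq:budget}
\sum_j\omega_j|E_j|/t_j\le C .
\end{equation}
We may assume that $f$ is smooth, convex and $[0,1]$-valued on a neighborhood of $K$. Indeed, if $\chi$ is a smooth probability density supported in $B$, then $x\mapsto\int f((1-\epsilon)x+\epsilon z/2)\chi(z)\,dz$ has these properties. As $\epsilon\downarrow0$ it converges to $f$ uniformly on compact subsets of the interior of $K$.

Let $\zeta(x)$ be the counterclockwise rotation of $\nabla\gamma(x)$ by a right angle. It is defined almost everywhere, and $\frac12\le\|\nabla\gamma\|\le1$. For $y\in\cM(x)$, the inequalities $1\ge\gamma(x\pm y)\ge\gamma(x)\pm\nabla\gamma(x)\cdot y$ show that the component of $y$ along $\nabla\gamma(x)$ has length at most $2t(x)$. Its component along $\zeta(x)$ has length at most $\sqrt{t(x)}$. Since $\nabla^2f$ is positive semidefinite, at almost every $x$ we have
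\begin{equation}\label{eq:quad}
y^\top(\nabla^2f)y\le8t\,\{t\,\Delta f+\zeta^\top(\nabla^2f)\zeta\}\qquad\text{for all }y\in\cM(x).
\end{equation}

Write $E_j^{(2)}=x_j+TB$ with $T$ linear, and apply Lemma~\ref{lem:interior}(ii) to $z\mapsto f(x_j+Tz)$. This gives
\[
\omega_j|E_j|\le C\int_{E_j^{(8)}}\sum_{i=1}^2(Te_i)^\top\nabla^2f(x)\,(Te_i)\,dx .
\]
For $x\in E_j^{(8)}$, \eqref{eq:slow} gives $Te_i\in\cM(x)$ and $t(x)\le\frac32t_j$. By \eqref{eq:quad} and (i),
\[
\sum_j\frac{\omega_j|E_j|}{t_j}\le C\int_K\{t\,\Delta f+\zeta^\top(\nabla^2f)\zeta\}\,dx .
\]
Lemma~\ref{lem:hessian} bounds this integral by an absolute constant, which proves \eqref{eq:budget}.

By (ii), each dyadic range of depths contributes at most $C$ to $\sum_jt_j^2/|E_j|$. H\"older's inequality therefore yields
\[
\sum_j\omega_j^{2/3}|E_j|^{1/3}\le\Big(\sum_j\frac{\omega_j|E_j|}{t_j}\Big)^{2/3}\Big(\sum_j\frac{t_j^2}{|E_j|}\Big)^{1/3}\le C\{\log(e/\tau)\}^{1/3}.\qedhere
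\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
In this proof constants may also depend on $\kappa$. Put
\[
N=nm,\qquad\delta(p)^2=\frac1m\int_{E^{(4)}}(\sqrt p-\sqrt{p_0})^2 .
\]
We have $P_0(S)\le m$ and $\omega\le3/2$. Also $|g_p|\le Cb$ on $E$ when $M_p\le M$. The left side of \eqref{eq:local} is therefore at most $Cbm=CbN/n$, and we may assume that $N$ exceeds a large constant.

\textbf{Step 1: Regularity near $p_0$.} Choose affine coordinates in which $E=B$, and let $F=f/a$ and $F_0=f_0/a$. Then $1\le F_0\le4$ on $4B$, and
\[
\delta(p)^2=|B|^{-1}\int_{4B}(F^{-\beta/2}-F_0^{-\beta/2})^2 .
\]
If $\delta(p)\le\delta$, Markov's inequality gives
\begin{equation}\label{eq:markov}
|\{x\in4B:|F-F_0|>u\}|\le C\delta^2/u^2\qquad(0<u\le1/2).
\end{equation}
Take $u=C_1\delta$, with $C_1$ so large that the right side is less than $2^{-d}|B|$, and assume $\delta\le1/(2C_1)$. Let $\ell$ be affine with $|F_0-\ell|\le\omega$ on $4B$. By Lemma~\ref{lem:interior}(i), the convex function $F-\ell$ has supremum norm and Lipschitz constant at most $4(\omega+C_1\delta)$ on $B$.

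The same bound applies to $F_0-\ell$, so $F-F_0$ is $C$-Lipschitz on $B$. If $|F-F_0|>1/2$ at a point of $B$, then $|F-F_0|>1/4$ on a set of volume at least $c$. This contradicts \eqref{eq:markov} for small $\delta$. We can therefore fix $\delta_0=\delta_0(d,s)\le1/(2C_1)$ such that $\delta(p)\le\delta_0$ implies $1/2\le F\le9/2$ on $B$.

On that range, $g_p=\log\{(1+(F_0/F)^\beta)/2\}$ is a bounded Lipschitz function of $F$, uniformly in $x$. For $0<\delta\le\delta_0$, let
\[
\mathcal G_\delta=\{g_p\one_S:p\in\Pds,\ \delta(p)\le\delta\},\qquad Z(\delta)=\sup_{g\in\mathcal G_\delta}|\nu_ng| .
\]
Write $\cN$ for covering numbers in the supremum norm. Then
\begin{equation}\label{eq:localentropy}
\log\cN(\epsilon,\mathcal G_\delta)\le C\Big(\frac{\omega+\delta}\epsilon\Big)^{d/2},\qquad|g|\le C,\qquad P_0g^2\le m\delta^2\quad(g\in\mathcal G_\delta).
\end{equation}
The first bound follows from Lemma~\ref{lem:entropy}(i). The last follows from $|g_p|\le|\sqrt{p/p_0}-1|$.

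\textbf{Step 2: Densities with $\delta(p)\le\delta_0$.} If $d\ge4$, apply Lemma~\ref{lem:maximal}(ii) with $\epsilon_0=N^{-2/d}$. By \eqref{eq:localentropy},
\[
\EE Z(\delta_0)\le CmN^{-2/d}\log(eN)\le Cm\eta,
\]
which suffices.

If $d\le3$, put $\delta_*^2=N^{-1}+\eta$. Since $N$ is large, $\delta_*\le\delta_0$. For $\delta_*\le\delta\le\delta_0$, the definition of $\eta$ gives $(1+\omega/\delta)^{d/2}\le CN\delta_*^2$. Hence
\[
\int_0^\delta\sqrt{1+\log\cN(\epsilon,\mathcal G_\delta)}\,d\epsilon\le C\delta(1+\omega/\delta)^{d/4}\le C\delta\delta_*\sqrt N .
\]
Lemma~\ref{lem:maximal}(iii) now gives $\{\EE Z(\delta)^3\}^{1/3}\le Cm\delta\delta_*$. Split the range of $\delta(p)$ dyadically, and use $(z-y)_+\le z^3/y^2$ for $z\ge0$ and $y>0$. The contribution to \eqref{eq:local} is at most
\[
\EE Z(\delta_*)+\sum_{i\ge1}\EE\big\{Z(2^i\delta_*\wedge\delta_0)-\kappa m4^{i-1}\delta_*^2\big\}_+\le Cm\delta_*^2\sum_{i\ge0}2^{-i}\le C\Big(\frac1n+m\eta\Big).
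\]

\textbf{Step 3: Densities with $\delta(p)>\delta_0$.} Here the offset exceeds $\kappa\delta_0^2m$, so brackets of a fixed relative size suffice. We return to the original coordinates. The function $q=\log(1+a^\beta p)$ takes values in $[0,b]$ and has convex upper level sets.

Fix $\epsilon\in(0,1]$. For $1\le i\le b/\epsilon$, use Lemma~\ref{lem:entropy}(ii) to enclose $E\cap\{q\ge i\epsilon\}$ in a set $D_i$ with excess volume at most $\epsilon|E|/b$. Then $\bar q=\epsilon+\epsilon\sum_i\one_{D_i}$ satisfies
\[
q\le\bar q\le b+1\ \text{ on }E,\qquad\int_E(\bar q-q)\le2\epsilon|E| .
\]
As $p$ varies, at most $\exp\{C(b/\epsilon)^{d+1}\}$ functions $\bar q$ occur.

On $E$ we have $\pi_0:=a^\beta p_0\in[4^{-\beta},1]$ and $g_p(x)=\Gamma(q(x),x)$, where
\[
\Gamma(z,x)=\log\frac{e^z-1+\pi_0(x)}{2\pi_0(x)},\qquad0\le\partial_z\Gamma\le4^\beta\quad(z\ge0).
\]
Thus $\bar g(x)=\Gamma(\bar q(x),x)\one_S(x)$ dominates $g_p\one_S$, is bounded in absolute value by $Cb$, and satisfies $P_0(\bar g-g_p\one_S)\le2\cdot4^\beta\epsilon m$. Choose the constant $\epsilon$ so that this is at most $y:=\kappa\delta_0^2m/2$. Let $Z'$ be the maximum of $|\nu_n\bar g|$ over the finitely many $\bar g$. Then $\nu_n(g_p\one_S)\le Z'+y$. By Lemma~\ref{lem:maximal}(i), the contribution to \eqref{eq:local} is at most
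\[
\EE(Z'-y)_+\le\frac{\EE Z'^2}y\le\frac{Cb^{d+3}}n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The case $s\ge0$ follows by \eqref{eq:nest} from the case $s=-1/\{d(d+1)\}$, for which $n_0=d+1$. So let $-1/d<s<0$ and $M_{p_0}=1$. Denote the supremum in \eqref{eq:upper} by $\Lambda_n$.

\textbf{Step 1: Reduction to an offset process.} Put $\bar p=(p+p_0)/2$. Concavity of the logarithm gives $\log(p/p_0)\le2g_p$. The inequalities $\log z\le2(\sqrt z-1)$ and $|\sqrt p-\sqrt{p_0}|\le4|\sqrt{\bar p}-\sqrt{p_0}|$ give
\[
P_0g_p\le-2H^2(\bar p,p_0)\le-\tfrac18H^2(p,p_0).
\]
Therefore
\begin{equation}\label{eq:basic}
\PP_n\log\frac p{p_0}+\frac18H^2(p,p_0)\le2\Big\{\nu_ng_p-\frac1{32}\int(\sqrt p-\sqrt{p_0})^2\Big\}.
\end{equation}
Take $M$ and $\Omega_n$ from Proposition~\ref{prop:bounded}. By part (ii) of that proposition and the Cauchy--Schwarz inequality,
\[
\EE\Lambda_n\one_{\Omega_n^c}\le Cn^{(d+1)/2}e^{-cn}\le C/n .
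\]
On $\Omega_n$, the left side of \eqref{eq:basic} is negative when $M_p>M$. We need only consider $M_p\le M$.

\textbf{Step 2: Decomposition.} Put $n_k=nw_k$. For each of the finitely many $k$ with $n_k>1$, choose an affine map $T_k$ with $B\subset T_kK_k\subset dB$. Apply Theorem~\ref{thm:cover} with
\[
K=T_kK_k,\qquad\tau=\tau_k:=n_k^{-2/(d+1)},\qquad A=T_kA_k\cap\{t\ge\tau_k\}.
\]
Let $E_{kj}$ be the preimages of the resulting ellipsoids under $T_k$.

The center $x$ of $E_{kj}$ has $f_0(x)\ge2^{k-1}$. Every point of $E_{kj}^{(4)}$ has the form $x+y/4$ with $x\pm y\in K_k$, and
\[
f_0(x+y/4)\ge\tfrac54f_0(x)-\tfrac14f_0(x-y)\ge2^{k-2}.
\]
Thus $2^{k-2}\le f_0\le2^k$ on $E_{kj}^{(4)}$. In particular, no point lies in more than $3C_d$ of the sets $E_{kj}^{(4)}$.

Choose disjoint Borel sets $S_{kj}\subset E_{kj}$ with the same union as the $E_{kj}$, and let $W$ be the rest of $\{p_0>0\}$. Let $R_{kj}$ be the supremum in \eqref{eq:local} for
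\[
E=E_{kj},\qquad S=S_{kj},\qquad a=2^{k-2},\qquad\kappa=1/(96C_d).
\]
When $M_p\le M$ we have $|g_p|\le G:=\log(2M/p_0)$. So \eqref{eq:basic} implies
\begin{equation}\label{eq:decomp}
\EE\Lambda_n\one_{\Omega_n}\le2\sum_{k,j}\EE R_{kj}+4P_0(G\one_W).
\end{equation}

\textbf{Step 3: The contribution of one layer.} Put $\rho=\min\{4/5,2/(d+1)\}$. On $A_k$ we have $G\le Ck$. By \eqref{eq:layers} and \eqref{eq:depth}, for every $k\ge1$,
\begin{equation}\label{eq:rest}
P_0(G\one_{W\cap A_k})\le Ckw_k\min\{1,n_k^{-2/(d+1)}\}\le Ckw_kn_k^{-\rho}.
\end{equation}

Now fix $k$ with $n_k>1$. Put $v_j=|T_kE_{kj}|$, and let $m_j,\omega_j,\eta_j,b$ be the quantities of Theorem~\ref{thm:local} for $E_{kj}$. Then $b\le Ck$, and $m_j\le Cw_kv_j$ by \eqref{eq:layers}. In the sums below, $u$ runs over the powers of $2$ in $(\tau_k/2,1]$.

By Theorem~\ref{thm:cover}(ii), the number of ellipsoids in this layer is at most
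\[
C\sum_uu^{-(d-1)/2}\le Cn_k^{1-\rho}.
\]
Hence the terms $b^{d+3}/n$ in \eqref{eq:local} add up to at most $Ck^{d+3}w_kn_k^{-\rho}$.

Suppose that $d\ne2$. Put $\alpha=4/5$ if $d=1$, and $\alpha=4/(2d+1)$ if $d\ge3$. Then $\eta_j\le C(nm_j)^{-\alpha}$. By H\"older's inequality and Theorem~\ref{thm:cover}(ii),
\[
\sum_jm_j\eta_j\le Cw_kn_k^{-\alpha}\sum_jv_j^{1-\alpha}\le Cw_kn_k^{-\alpha}\sum_uu^{1-\alpha(d+1)/2}.
\]
For $d=1$ the last exponent is $1/5$, and the sum over $u$ is bounded. For $d\ge3$ the exponent is $-1/(2d+1)$, and the sum is at most $C\tau_k^{1-\alpha(d+1)/2}=C\tau_kn_k^\alpha$. In both cases $\sum_jm_j\eta_j\le Cw_kn_k^{-\rho}$.

For $d=2$, apply Theorem~\ref{thm:cover}(iii) to $2^{-k}f_0\circ T_k^{-1}$. This gives
\[
\sum_jm_j\eta_j\le Cw_kn_k^{-2/3}\sum_j\omega_j^{2/3}v_j^{1/3}\le Cw_kn_k^{-2/3}(\log n)^{1/3}.
\]

\textbf{Step 4: Summation.} These bounds and \eqref{eq:rest} show that layer $k$ contributes at most $Ck^{d+3}w_k^{1-\rho}r_n$ to \eqref{eq:decomp}. Since $\beta>d$, the weights $w_k$ decrease geometrically. The sum over $k$ is therefore at most $Cr_n$.
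\end{proof}

For the lower bounds we use Assouad's method. Call a family of densities $\{p_\sigma:\sigma\in\{0,1\}^J\}$ an \emph{$(n,c_*,C_*)$-cube of dimension $J$} if
\[
\frac{c_*}n\|\sigma-\sigma'\|_1\le H^2(p_\sigma,p_{\sigma'})\le\frac{C_*}n\|\sigma-\sigma'\|_1\qquad\text{for all }\sigma,\sigma'.
\]
For $d\ne2$ the cubes below are variants of those in \cite{KS}. For $d=2$ we spread the curvature of the density evenly over order $\log n$ scales near a parabolic boundary, and perturb it at all these scales.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For (i) and (ii) we may assume $s\ge1$, by \eqref{eq:nest}. We first prove the following.

\smallskip
\noindent\emph{Claim.} There are a nonempty $H$-compact set $\mathcal Q\subset\Pds$ and a constant $C_*$ with this property. For every nonempty relatively open $\mathcal U\subset\mathcal Q$ there is $c_*>0$ such that, for all large $n$, $\mathcal U$ contains an $(n,c_*,C_*)$-cube of dimension $J\ge c_*nr_n$.
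\smallskip

\textbf{Step 1: The claim for $d=2$.} Let $\Xi=\{(x,y):0\le x\le1,\ x^2\le y\le3\}$. Let $\mathcal Q$ consist of the densities proportional to $\phi^{1/s}\one_\Xi$, where $\phi:\Xi\to[1,4]$ is concave and upper semicontinuous. A uniformly bounded sequence of concave functions has a subsequence that converges locally uniformly in the interior of $\Xi$. So $\mathcal Q$ is compact.

Put $u=y-x^2$ and $L=\lfloor\frac14\log_2n\rfloor$. Let $\Phi$ equal $\log$ on $[4^{-L-1},\infty)$, extended to the left by its tangent line. Since $\Phi$ is concave and increasing, the function
\[
\phi_*=3+\frac{\Phi(u)}{2L}
\]
is concave on $\Xi$. For large $n$ it takes values in $[2,7/2]$.

Let $Q=[0,\frac12]\times[\frac12,1]$. In the interior of $Q$ we have $\frac14<u<1$, and for $v\in\RR^2$,
\begin{equation}\label{eq:strong}
-v^\top\nabla^2(\log u)\,v=\frac{(v_2-2xv_1)^2}{u^2}+\frac{2v_1^2}u\ge\frac12\|v\|^2 .
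\end{equation}
For $1\le k\le L$ and $0\le i<2^k$, put $x_0=i2^{-k}$ and define the affine map
\[
T_{ki}(x,y)=\big(x_0+2^{-k}x,\ x_0^2+2^{1-k}x_0x+4^{-k}y\big).
\]
It has determinant $8^{-k}$ and satisfies $u\circ T_{ki}=4^{-k}u$. The parallelograms $T_{ki}Q$ lie in $\Xi\cap\{y\le2\}$. Their interiors are disjoint, because different $k$ give different ranges of $u$, and different $i$ give different ranges of $x$. By \eqref{eq:strong}, $-\nabla^2(\phi_*\circ T_{ki})\succeq I/(4L)$ in the interior of $Q$.

Fix a nonzero smooth $\psi$ with compact support in $(0,1)^2$, with $0\le\psi\le1/2$ and $\|\nabla^2\psi\|_{\rm op}\le1/16$. Put
\[
J_k=\big\lceil(n/L^2)^{1/6}2^{-k/2}\big\rceil .
\]
Since $2^{L/2}\le n^{1/8}$, the number inside the ceiling is at least $1$ for large $n$. Divide $Q$ into $J_k^2$ equal squares. For each $k$, each $i$, and each of these squares, with lower left corner $z_0$, define a function $\psi_j$ by
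\[
\psi_j(T_{ki}z)=L^{-1}J_k^{-2}\,\psi\big(2J_k(z-z_0)\big).
\]
The $\psi_j$ have disjoint supports. Their norms and their number $J$ satisfy
\[
\int\psi_j^2\asymp8^{-k}L^{-2}J_k^{-6}\asymp\frac1n,\qquad J=\sum_{k=1}^L2^kJ_k^2\ge(nL)^{1/3}\ge cnr_n .
\]
The Hessian of $\psi_j\circ T_{ki}$ has norm at most $1/(4L)$. So $\phi_\sigma=\phi_*+\sum_j\sigma_j\psi_j$ is locally concave, hence concave, and it takes values in $[1,4]$.

Let $\mathcal U$ contain the density generated by $\phi$. For a small fixed $\epsilon\in(0,1)$, all the densities proportional to
\[
q_\sigma=\{(1-\epsilon)\phi+\epsilon\phi_\sigma\}^{1/s}\one_\Xi
\]
lie in $\mathcal U$. We have $\int(\sqrt{q_\sigma}-\sqrt{q_{\sigma'}})^2\asymp\epsilon^2\|\sigma-\sigma'\|_1/n$, and the $q_\sigma$ agree on $\Xi\cap\{y>2\}$. Lemma~\ref{lem:assouad}(i) now proves the claim.

\textbf{Step 2: The claim for $d\ne2$.} For $d=1$, repeat the argument with $\Xi=[0,1]$, $\phi_*(x)=3-x^2$ and $J=\lceil n^{1/5}\rceil$. Use $\psi_j(x)=J^{-2}\psi(2Jx-j+1)$ for $1\le j\le J$, where $\psi$ is a bump on $(0,1)$ with the same bounds. Again $\int\psi_j^2\asymp1/n$, and the $q_\sigma$ agree on $[\frac12,1]$.

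For $d\ge3$, let $\mathcal Q$ consist of the uniform densities on convex bodies $K$ with $B\subset K\subset2B$. It is compact by Blaschke's selection theorem. Every $\mathcal U$ contains the uniform density on a body $K$ that is the Minkowski sum of a polytope and a small ball, and that contains $B$ in its interior. The boundary of $K$ contains an open piece of a sphere. Caps of volume $1/n$ within this piece have diameter $O(n^{-1/(d+1)})$. For large $n$ we can therefore choose $J\ge c(K)n^{(d-1)/(d+1)}=c(K)nr_n$ disjoint ones. Let $q_\sigma$ be the indicator of the convex body obtained by cutting off the caps with $\sigma_j=1$. Then $\int(\sqrt{q_\sigma}-\sqrt{q_{\sigma'}})^2=\|\sigma-\sigma'\|_1/n$. For large $n$ the $q_\sigma$ agree on $B$ and their normalizations lie in $\mathcal U$. Lemma~\ref{lem:assouad}(i) again applies.

\textbf{Step 3: Parts (i) and (ii).} The claim with $\mathcal U=\mathcal Q$ and Lemma~\ref{lem:assouad}(ii) give (i) for large $n$. The minimax risk is nonincreasing in $n$, so (i) holds for all $n\ge2$.

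For (ii), suppose that $H^2(\widetilde p_n,p)=O_p(\epsilon_n)$ under every $p\in\mathcal Q$. The functions
\[
\mathcal R_n(p)=\EE_p\min\{1,\ H^2(\widetilde p_n,p)/\sqrt{\epsilon_nr_n}\}
\]
are continuous on $\mathcal Q$ and tend to $0$ pointwise. By Baire's theorem, there is a nonempty relatively open $\mathcal U$ with $\sup_{\mathcal U}\mathcal R_n\le e^{-4C_*}/8$ for all large $n$. The cubes in $\mathcal U$ satisfy
\[
\frac{4n}{c_*J}\le\frac4{c_*^2r_n}\le\frac1{\sqrt{\epsilon_nr_n}}
\]
for large $n$. Lemma~\ref{lem:assouad}(ii) then gives $\sup_{\mathcal U}\mathcal R_n\ge e^{-4C_*}/4$, a contradiction.

\textbf{Step 4: Part (iii).} Define $R_0=1$, $\log(R_{j+1}/R_j)=3\cdot2^{jd}$, and $\ell_j(r)=2^j(r-R_j)$. For $\sigma\in\{0,1\}^n$ put $I_\sigma=\{0,2,\dots,2n-2\}\cup\{2i-1:\sigma_i=1\}$ and
\[
F_\sigma=\max\Big\{1,\ \max_{j\in I_\sigma}\ell_j\Big\},\qquad q_\sigma(x)=\frac1nF_\sigma(\|x\|)^{-d}\,\one\{\|x\|\le R_{2n}\}.
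\]
Since $F_\sigma$ is convex and nondecreasing, the normalization of $q_\sigma$ lies in $\mathcal P_{d,-1/d}$. For $0\le j<2n$ we have three facts.
\begin{enumerate}[label=(\alph*)]
\item On $[R_j,R_{j+1}]$, $2^{j-3}r\le F_\sigma(r)\le2^jr$. For the lower bound, use $\ell_i$ with $i$ the even member of $\{j-2,j-1\}$ if $j\ge2$, and $\max\{1,r-1\}\ge r/2$ otherwise.
\item On $[4R_j,R_{j+1}]$, $F_\sigma(r)=\ell_j(r)\ge\frac34\,2^jr$ if $j\in I_\sigma$, and $F_\sigma(r)\le\frac12\,2^jr$ otherwise.
\item For odd $j$, the line $\ell_j$ affects $q_\sigma$ only where $R_j\le\|x\|\le2R_{j+1}$. Indeed, $\ell_j\le0$ to the left of this interval and $\ell_j\le\ell_{j+1}$ to the right.
\end{enumerate}
The integral of $(2^jr)^{-d}r^{d-1}$ equals $3$ over $[R_j,R_{j+1}]$ and exceeds $1$ over $[4R_j,R_{j+1}]$. It follows that
\[
\int q_\sigma\asymp1,\qquad\int(\sqrt{q_\sigma}-\sqrt{q_{\sigma'}})^2\asymp\|\sigma-\sigma'\|_1/n .
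\]
The $q_\sigma$ agree on the annuli $\{4R_j\le\|x\|\le R_{j+1}\}$ with $j$ even, which have total mass at least $c$. By Lemma~\ref{lem:assouad}(i), their normalizations form a cube of dimension $n$ with constants depending only on $d$. Lemma~\ref{lem:assouad}(ii) and monotonicity in $n$ prove (iii).
\end{proof}

\section{Appendix: technical lemmas and inequalities}\label{sec:app}

\begin{lemma}\label{lem:interior}
Let $F:4B\to(-\infty,\infty]$ be convex.
\begin{enumerate}[label=(\roman*)]
\item If $|F|\le\epsilon$ outside a set $Z$ with $|Z|<2^{-d}|B|$, then $|F|\le3\epsilon$ on $2B$, and $F$ is $4\epsilon$-Lipschitz on $B$.
\item If $F$ is smooth, then $\omega(F,2B)\le C\int_{4B}\Delta F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $x\in3B$ there is $y\in B$ with $x\pm y\notin Z$, so $F(x)\le\epsilon$. For $x\in2B$ there is $y\in\frac12B$ with $x+y\notin Z$, so $F(x)\ge2F(x+y)-F(x+2y)\ge-3\epsilon$. The Lipschitz constant of a convex function on $B$ is at most its oscillation on $2B$.

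(ii) Two applications of the $L_1$ Poincar\'e inequality give an affine $\ell$ with
\[
\int_{4B}|F-\ell|\le C\int_{4B}\|\nabla^2F\|_{\rm op}\le C\int_{4B}\Delta F .
\]
Apply Markov's inequality and then (i) to $F-\ell$.
\end{proof}

\begin{lemma}\label{lem:hessian}
Let $K\subset\RR^2$ be a convex body with $B\subset K\subset2B$. Let $f$ be smooth, convex and $[0,1]$-valued on a neighborhood of $K$. Let $\zeta$ be the counterclockwise rotation of $\nabla\gamma$ by a right angle. Then
\[
\int_Kt\,\Delta f\le16,\qquad\int_K\zeta^\top(\nabla^2f)\zeta\le2\pi .
\]
\end{lemma}

\begin{proof}
On a horizontal or vertical chord of $K$, identified with $[a,b]$, we have $t(x)\le\min\{x-a,b-x\}$. Moreover
\[
\int_a^b\min\{x-a,b-x\}f''(x)\,dx=f(a)+f(b)-2f\Big(\frac{a+b}2\Big)\le2 .
\]
Integrating over the chords in both directions gives the first bound.

For the second bound, suppose first that $\partial K$ is smooth. Parametrize it counterclockwise by a periodic curve $\xi(z)$ with $\det(\xi,\xi')=1$. At the point $r\xi(z)$ we have $\nabla\gamma\cdot\xi=1$ and $\nabla\gamma\cdot\xi'=0$. Hence $\zeta(r\xi)=\xi'$ and $\|\xi'\|\le1$.

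Differentiating $\det(\xi,\xi')=1$ gives $\xi''=-k\xi$, where $k=\det(\xi',\xi'')$. If $\vartheta$ is the angle of the tangent, then $k=\|\xi'\|^2\vartheta'$. By convexity, $k\ge0$ and $\oint k\,dz\le2\pi$. Now
\[
\partial_z^2\{f(r\xi)\}=r^2\,\xi'^\top\nabla^2f(r\xi)\,\xi'-rk\,\partial_r\{f(r\xi)\},
\]
and the left side integrates to zero over a period. The area element is $r\,dr\,dz$, so
\[
\int_K\zeta^\top(\nabla^2f)\zeta=\int_0^1\oint k\,\partial_r\{f(r\xi)\}\,dz\,dr=\oint k(z)\{f(\xi(z))-f(0)\}\,dz\le2\pi .
\]
This argument did not use $K\subset2B$.

For general $K$, take smooth convex bodies $K_i\supset K$ that converge to $K$. Their gauges converge to $\gamma$. By convexity, their gradients converge to $\nabla\gamma$ wherever $\gamma$ is differentiable. The integrands are nonnegative, so Fatou's lemma completes the proof.
\end{proof}

The remaining three lemmas are standard. Recall that $\cN(\epsilon,\mathcal G)$ is the covering number in the supremum norm.

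\begin{lemma}\label{lem:entropy}
\begin{enumerate}[label=(\roman*)]
\item The class $\mathcal G$ of convex functions on $B$ with supremum norm and Lipschitz constant at most $A$ satisfies $\log\cN(\epsilon,\mathcal G)\le C(A/\epsilon)^{d/2}$ for all $\epsilon>0$.
\item For an ellipsoid $E$ and $0<\epsilon\le1$, there is a family of at most $\exp(C\epsilon^{-d})$ Borel sets such that every convex $D\subset E$ lies in a member $D'$ with $|D'\setminus D|\le\epsilon|E|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Bronshtein's theorem \cite{Br}; see also \cite[Corollary~2.7.10]{VW}. For (ii), assume $E=B$, and let $D'$ be the union of the cubes that meet $D$ in a fixed grid of side $c\epsilon$. Steiner's formula and the monotonicity of intrinsic volumes give the volume bound when $c$ is small.
\end{proof}

\begin{lemma}\label{lem:maximal}
Let $\mathcal G$ be a class of measurable functions that are bounded in absolute value by $b$ and vanish off a set $S$ with $P_0(S)\le m$. Put $Z=\sup_{g\in\mathcal G}|\nu_ng|$. The following bounds hold with absolute constants.
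\begin{enumerate}[label=(\roman*)]
\item If $\mathcal G$ is finite, then $\EE Z^2\le Cb^2m\log(2\#\mathcal G)/n$.
\item For $0<\epsilon_0\le b$,
\[
\EE Z\le C\Big\{m\epsilon_0+\sqrt{m/n}\int_{\epsilon_0}^{2b}\sqrt{1+\log\cN(\epsilon,\mathcal G)}\,d\epsilon\Big\}.
\]
\item If $P_0g^2\le m\delta^2$ for all $g\in\mathcal G$, and $I=\int_0^\delta\sqrt{1+\log\cN(\epsilon,\mathcal G)}\,d\epsilon$, then
\[
(\EE Z^3)^{1/3}\le C\big\{I\sqrt{m/n}+bI^2/(n\delta^2)\big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A function with $|g|\le\epsilon\one_S$ has $\PP_n|g|\le\epsilon\PP_n(S)$ and $\PP_ng^2\le\epsilon^2\PP_n(S)$. After symmetrization and conditioning on the sample, (i) is the sub-Gaussian maximal inequality, and (ii) is Dudley's chaining bound stopped at scale $\epsilon_0$ \cite[Sections~2.2--2.3]{VW}.

For (iii), an $\epsilon$-net gives brackets $[g-\epsilon\one_S,g+\epsilon\one_S]$ of $L_2(P_0)$-size at most $2\epsilon\sqrt m$. The bracketing inequality \cite[Lemma~3.4.2]{VW} then gives the stated bound for $\EE Z$. The Hoffmann-J{\o}rgensen inequality \cite[Proposition~A.1.6]{VW} gives $(\EE Z^3)^{1/3}\le C(\EE Z+b/n)$, and $I\ge\delta$.
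\end{proof}

\begin{lemma}\label{lem:assouad}
\begin{enumerate}[label=(\roman*)]
\item Let $q,q'\ge0$ have integrals at most $A$, and suppose that they agree on a set $D$ with $\int_Dq\ge1/A$. Then their normalizations $p,p'$ satisfy $H^2(p,p')\asymp\int(\sqrt q-\sqrt{q'})^2$, with constants depending only on $A$.
\item For an $(n,c_*,C_*)$-cube of dimension $J$ with $n\ge2C_*$, every estimator satisfies
\[
\max_\sigma\EE_{p_\sigma}\min\Big\{1,\ \frac{4n}{c_*J}H^2(\widetilde p_n,p_\sigma)\Big\}\ge\frac14e^{-4C_*}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $z=\|\sqrt q\|_2$, $z'=\|\sqrt{q'}\|_2$ and $\Delta=\|\sqrt q/z-\sqrt{q'}/z'\|_2$. Both $z$ and $z'$ lie in $[A^{-1/2},A^{1/2}]$. The triangle inequality gives $\Delta\le2\|\sqrt q-\sqrt{q'}\|_2/z$. Restricting the norm to $D$ gives $|1/z-1/z'|\le A^{1/2}\Delta$. Hence $\|\sqrt q-\sqrt{q'}\|_2/z\le(1+A)\Delta$.

(ii) Let $\widehat\sigma$ minimize $H(\widetilde p_n,p_\sigma)$ over the cube. Then $H(p_{\widehat\sigma},p_\sigma)\le2H(\widetilde p_n,p_\sigma)$, so the minimum in the statement is at least $\|\widehat\sigma-\sigma\|_1/J$. By Le Cam's inequality, the two error probabilities of any test between neighboring vertices sum to at least
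\[
\tfrac12(1-C_*/n)^{2n}\ge\tfrac12e^{-4C_*}.
\]
Averaging over $\sigma$ and over the coordinates proves the bound.
\end{proof}

\end{document}
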